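\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Xb}{\overline X}
\newcommand{\meta}{\mathrm{meta}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Itheorem}{Theorem}
\renewcommand{\theItheorem}{\Alph{Itheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

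\title[Metabelian Grothendieck conjecture without Galois action]
{The metabelian Grothendieck conjecture for affine curves over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a metabelian Grothendieck conjecture in which no Galois action appears. A curve of genus $g$ over $\overline{\F}_p$ with at least $\frac32g^2+2g+5$ cusps, whose Jacobian contains no ordinary elliptic curve, is determined as a scheme by the maximal metabelian quotient of its tame fundamental group. So is every hyperbolic curve of genus zero, and every sufficiently small open subset of an arbitrary curve. For odd $p$, the corresponding statement over $\overline{\F_p(t)}$ is false.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Grothendieck's anabelian conjecture recovers a hyperbolic curve over a finitely generated field from its fundamental group, equipped with the projection to the Galois group of the field. It was established by H.~Nakamura \cite{Nak90}, A.~Tamagawa \cite{Tam97} and S.~Mochizuki \cite{Moc99}. Tamagawa later found evidence that in positive characteristic the Galois group is not needed. Over $\overline{\F}_p$, his conjecture reads as follows (see \cite{Tam03,Yan20}):

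\begin{quote}\itshape
Two hyperbolic curves over $\overline{\F}_p$ are isomorphic as schemes if and only if their tame fundamental groups are isomorphic as profinite groups.
\end{quote}

Tamagawa proved this in genus zero \cite{Tam03}, and Y.~Yang extended that case to open homomorphisms and to stable curves \cite{Yan20}. A.~Sarashina \cite{Sar20} studied once-punctured elliptic curves by means of the \'etale fundamental group. In arbitrary genus, the published result is a finiteness theorem, due to M.~Raynaud, F.~Pop, M.~Sa\"idi and Tamagawa: only finitely many curves share a given tame fundamental group (see \cite{Tam04}).

\bigskip
\noindent{\bf The metabelian quotient without Galois action}
\bigskip

For a profinite group $G$, let $G^{\meta}$ be its quotient by the second closed derived subgroup. N.~Yamaguchi \cite{Yam24} showed that a curve of genus zero with at least five cusps over a finite field is determined, up to Frobenius twist, by its geometrically metabelian fundamental group. He deduced analogous results over finitely generated fields. He has since treated all hyperbolic curves not of type $(1,1)$, over finite fields and over fields finitely generated over $\Q$ \cite{Yam26}. These proofs count rational points, so they depend on the action of Frobenius.

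We ask whether one can discard the Galois action and pass to the metabelian quotient at the same time. Write $\Delta_X$ for the tame fundamental group of a smooth connected curve $X$ over an algebraically closed field. Its abelianization depends only on the type and the $p$-rank of $X$, so no shorter solvable truncation could suffice. Our main theorem gives a positive answer for curves of arbitrary genus, under two assumptions.

\begin{Itheorem}[Theorem~\ref{main}]\label{A}
Let $X_1$ and $X_2$ be smooth connected curves over $\overline{\F}_p$, with $X_1$ of type $(g,r)$. Assume either that $g=0$ and $r\ge3$, or that $r\ge\frac32g^2+2g+5$ and the Jacobian of the compactification of $X_1$ contains no ordinary elliptic curve. Then
\begin{equation}\label{GC}
X_1\cong X_2\ \text{as schemes}\iff\Delta_{X_1}^{\meta}\cong\Delta_{X_2}^{\meta}.
\end{equation}
\end{Itheorem}

The condition on the Jacobian holds, for example, when it is simple and $g\ge2$. It becomes unnecessary after finitely many suitable points are removed.

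\begin{Itheorem}[Theorem~\ref{main}]\label{B}
Every smooth connected curve over $\overline{\F}_p$ has a dense open subset $X_0$ such that \eqref{GC} holds for every dense open $X_1\subset X_0$ and every smooth connected curve $X_2$ over $\overline{\F}_p$.
\end{Itheorem}

In particular, Tamagawa's conjecture holds for all these curves. The restriction on the base field cannot be dropped.

\begin{Itheorem}[Theorem~\ref{counter}]\label{C}
Let $p$ be odd. There are infinitely many curves of type $(0,5)$ over $\overline{\F_p(t)}$, pairwise non-isomorphic as schemes, whose groups $\Delta^{\meta}$ are all isomorphic.
\end{Itheorem}

We use only one invariant of $\Delta^{\meta}$: the function that sends a character to its generalized Hasse--Witt invariant. The main idea is that this function records the stable ranks of certain products of operators on differential forms. Each operator multiplies by a unit and then applies a high power of the Cartier operator. Suitable products act on an affine line, and the resulting affine group recovers the field structure.

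The averaging over theta divisors in Section~\ref{s2} is Tamagawa's method \cite{Tam03}, and the use of characters with maximal invariant is due to Yang \cite{Yan21}. Viewing Cartier operators as a finite automaton goes back to G.~Christol \cite{Chr79}. The degree argument in Section~\ref{s6} follows an idea of H.~Derksen \cite{Der07}.

The bound on $r$ comes from Proposition~\ref{kill}, and the condition on the Jacobian enters only through Lemma~\ref{hit}. We do not know whether Theorem~\ref{A} holds for all hyperbolic curves, nor whether Theorem~\ref{C} holds for $p=2$.

Section~\ref{s1} reviews generalized Hasse--Witt invariants. Sections~\ref{s2} and~\ref{s3} recover the cusps and the characters attached to units. Section~\ref{s4} studies the operators just described. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{s5}, and Theorem~\ref{C} in Section~\ref{s6}.

\section*{Notation and conventions}

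The field $k$ is algebraically closed of characteristic $p>0$. In Sections~\ref{s2}--\ref{s5} it is $\overline{\F}_p$. For $i=1,2$, let $\Xb_i$ be a smooth proper connected curve of genus $g_i$ over $k$, with function field $K_i$ and Jacobian $J_i$. Let $E_i$ be a set of $r_i$ closed points, the \emph{cusps}, and put $X_i=\Xb_i\setminus E_i$ and $\Delta_i=\Delta_{X_i}$. The index is dropped in statements about a single curve.

A divisor class is \emph{cuspidal} if it contains a divisor supported on $E$. Over $\overline{\F}_p$ the group $J(k)$ is torsion, so there are finitely many cuspidal classes of each degree. We write $J[p']$ for the prime-to-$p$ torsion of $J(k)$, and $x_p$ for the $p$-primary component of a torsion point $x$. The fractional part of a real number $x$ is $\langle x\rangle\in[0,1)$. The \emph{stable rank} of a linear or semilinear endomorphism of a finite-dimensional space is the rank of its high powers.

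\section{Generalized Hasse--Witt invariants and theta divisors}\label{s1}

This section collects standard facts; see \cite[\S\S2--3]{Tam03}.

Let $A$ be the group of characters $\Delta\to k^\times$ of finite order, written additively. A \emph{Kummer generator} of $\chi\in A$ is a nonzero $y\in K^{\mathrm{sep}}$ on which the Galois group acts through $\chi$. Its divisor has coefficients in $\Z_{(p)}$ and is integral on $X$. Put
\[
a(\chi)=-\dv(y)\bmod\Z,\qquad L(\chi)=\text{the class of }\lceil\dv(y)\rceil .
\]
The map $L$ identifies the unramified characters with $J[p']$, and there is an exact sequence
\[
0\to J[p']\to A\xrightarrow{\,a\,}A_0\to0,\qquad
A_0=\Bigl\{a\in(\Z_{(p)}/\Z)^E\Bigm|\sum a_P=0\Bigr\}.
\]
For $a\in(\mathbb R/\Z)^E$ put
\[
s(a)=\sum_P\langle a_P\rangle,\qquad D(a)=\sum_P\lfloor p\langle a_P\rangle\rfloor P .
\]
Then $\deg L(\chi)=s(a(\chi))$ and $L(p\chi)=pL(\chi)-D(a(\chi))$.

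The \emph{generalized Hasse--Witt invariant} of $\chi$ is $\gamma(\chi)=\dim_kH^1(\Delta,k(\chi))$. A cocycle defines a homomorphism to the metabelian group $k\rtimes k^\times$. Hence the pair $(A,\gamma)$ depends only on $\Delta^{\meta}$.

Let $\Omega_\chi=y\,\Omega_{K/k}$. We regard its elements as rational forms on the cyclic cover of $\Xb$ defined by $\chi$. For $Z\subset E$, let $\Omega_\chi(Z)$ consist of those without poles outside the preimage of $Z$. Then $\Omega_\chi(\emptyset)\cong H^0(\Xb,\omega\otimes L(\chi))$, which has dimension $g-1+s(a(\chi))$ if $\chi\ne0$.

The Cartier operator $C$ maps $\Omega_{p\chi}$ to $\Omega_\chi$ and satisfies $C(f^p\eta)=fC(\eta)$. It takes $p$-th roots of residues and lowers the order of every multiple pole. If $p^n\chi=\chi$, then $\Omega_\chi$ is therefore the direct sum of a part $\Omega_\chi^{\sst}$, on which $C^n$ is bijective, and a part on which $C^n$ is locally nilpotent. Forms in $\Omega_\chi^{\sst}$ have at most simple poles. Artin--Schreier theory and Serre duality give
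\begin{equation}\label{HW}
\gamma(\chi)=\dim\Omega_\chi(\emptyset)^{\sst}=\gamma(p\chi).
\end{equation}
For $r\ge1$, the residue sequence then gives
\begin{equation}\label{HWlog}
\dim\Omega_\chi(E)^{\sst}=\gamma(\chi)+\#\{P\in E\mid a(\chi)_P=0\}-\delta_{\chi,0}.
\end{equation}

Let $0\le D\le(p-1)E$ be a divisor of degree $(p-1)s$, with $s\in\Z$. Writing $\mathrm{Fr}$ for the absolute Frobenius, put
\[
\mathcal B_D=\ker\bigl(C\colon\mathrm{Fr}_*\omega(-D)\to\omega\bigr),\qquad
\Theta_D=\{L\in\Pic^s\mid H^0(\mathcal B_D\otimes L)\ne0\}.
\]
The bundle $\mathcal B_D\otimes L$ has rank $p-1$ and Euler characteristic $0$. So $\Theta_D$ is either all of $\Pic^s$, or the support of an effective divisor algebraically equivalent to $p-1$ times the classical theta divisor.

\begin{lemma}\label{theta}
\begin{enumerate}[(1)]
\item If $P\in E$ does not occur in $D$, then $\Theta_{D+(p-1)P}=\Theta_D+P$.
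\item If $s\in\{0,1,r-1\}$, then $\Theta_D\ne\Pic^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A form killed by $C$ has no residues, so $\mathcal B_{D+(p-1)P}(P)=\mathcal B_D$.

(2) The Serre dual of $\mathcal B_D$ is $\mathrm{Fr}_*\mathcal O(D)/\mathcal O$. Its twist by a general line bundle of degree $-s$ has no cohomology, by Raynaud \cite[Th\'eor\`eme 4.1.1]{Ray82} for $s=0$ and by Tamagawa \cite[Theorem 2.5]{Tam03} for $s=1$. Differentiation identifies this dual with $\mathcal B_{(p-1)E-D}(E)$. Hence $\Theta_{(p-1)E-D}=E-\Theta_D$, which settles $s=r-1$.
\end{proof}

Suppose that $s(p^na(\chi))=s\ge1$ for all $n\ge0$. We call such a character \emph{defective} if $\gamma(\chi)<g-1+s$. All the spaces $\Omega_{p^n\chi}(\emptyset)$ have dimension $g-1+s$, so \eqref{HW} gives
\begin{equation}\label{defect}
\chi\text{ is defective}\iff L(p^n\chi)\in\Theta_{D(p^na(\chi))}\text{ for some }n\ge0.
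\end{equation}

\section{A group-theoretical reconstruction of the cusps}\label{s2}

Here we recover the map $a$ from the set where $\gamma$ is largest. For $r\ge2$ put
\begin{gather*}
\Sigma=\{\chi\ne0\mid\gamma(\chi)=g+r-2\},\\
\mathcal S=\{b\in A_0\mid b_P\ne0\text{ for all }P,\ s(p^nb)=1\text{ for all }n\ge0\}.
\end{gather*}
Let $q$ be a power of $p$. An element $b\in A_0[q-1]$ lies in $\mathcal S$ if and only if its \emph{numerators} $(q-1)\langle b_P\rangle$ are positive and add up to $q-1$ without carrying in base $p$.

\begin{lemma}\label{count}
Let $r\ge2$. The maximum of $\gamma$ on $A\setminus\{0\}$ is $g+r-2$, and $a(\Sigma)=-\mathcal S$. Moreover, let $q=p^n$ and $b\in\mathcal S\cap A_0[q-1]$. Among the $\chi\in A[q-1]$ with $a(\chi)=-b$, the proportion outside $\Sigma$ is $O(n/q^2)$, uniformly in $b$.
\end{lemma}

\begin{proof}
For $\chi\ne0$ and all $j$ we have $\gamma(\chi)\le g-1+s(p^ja(\chi))\le g+r-2$. Equality throughout forces $a(\chi)\in-\mathcal S$.

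Fix $b$. As $\chi$ varies, each $L(p^j\chi)$ runs bijectively through a coset of $J[q-1]$. Such a coset is cut out by divisors of degree $O(q^2)$. By Lemma~\ref{theta}(2) and B\'ezout's inequality, it meets $\Theta_{D(-p^jb)}$ in $O(q^{2g-2})$ points (in none if $g=0$). Now apply \eqref{defect} with $0\le j<n$. Since $q$ can be taken arbitrarily large for a given $b$, we get $-b\in a(\Sigma)$.
\end{proof}

\begin{lemma}\label{torus}
Let $\mathcal G$ be the closed set $\{b\in(\mathbb R/\Z)^E\mid s(p^nb)\le1\text{ for all }n\ge0\}$. Let $H$ be a closed connected subgroup of $(\mathbb R/\Z)^E$. If some coset of $H$ meets $\mathcal G$ in a set of positive Haar measure, then at most two coordinates are nonzero on $H$.
\end{lemma}

\begin{proof}
Identify the coset $b+H$ with $(\mathbb R/\Z)^d$, and let $\epsilon>0$. By Lebesgue's density theorem, $\mathcal G$ has density greater than $1-\epsilon$ in some cube of side $p^{-n}$. Since $p\mathcal G\subset\mathcal G$, it has measure greater than $1-\epsilon$ in $p^nb+H$. The mean of $s$ on this coset is thus at most $1+r\epsilon$. Each coordinate that is nonzero on $H$ contributes $1/2$ to that mean.
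\end{proof}

\begin{proposition}\label{cusps}
Assume that $r_1\ge3$ and $\Delta_1^{\meta}\cong\Delta_2^{\meta}$. Then $(g_1,r_1)=(g_2,r_2)$. Moreover, after a suitable identification $E_1=E_2$, there is an isomorphism $\varphi\colon A_1\to A_2$ that preserves both $\gamma$ and $a$.
\end{proposition}

\begin{proof}
Let $\varphi\colon A_1\to A_2$ be the induced isomorphism, which preserves $\gamma$. Write $A\cong(\Z_{(p)}/\Z)^c$. By Lemma~\ref{count}, the number $2\max_{\chi\ne0}\gamma(\chi)-c$ equals $r-3$ if $r\ge2$. It is at most $-2$ if $r\le1$. Hence the types agree, and $\varphi(\Sigma_1)=\Sigma_2$.

For distinct cusps $P,Q$, let $A_{PQ}\cong(\Z_{(p)}/\Z)^{2g+1}$ be the group of characters unramified outside $P$ and $Q$. Let $q=p^n$ be large, and prescribe the numerators $1,p,\dots,p^{r-3}$ at the other cusps. They can be completed to an element of $\mathcal S$ in $(p-1)^{r-2}p^{n-r+2}-2$ ways. By Lemma~\ref{count}, some coset of $A_{1,PQ}[q-1]$ has a proportion at least $p^{2-r}-o(1)$ of its elements in $\Sigma_1$.

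Put $B=\varphi(A_{1,PQ})$. Then some coset of $a(B[q-1])$ has at least the same proportion of its elements in $\mathcal G$. Let $H$ be the closure of $a(B)$ in $(\mathbb R/\Z)^{E_2}$. It is connected because $B$ is divisible, and nonzero because $B$ has corank greater than $2g$. Along $n=j!$, the uniform measures on $a(B[q-1])$ converge to the Haar measure of $H$. Passing to a convergent subsequence of cosets, we see that Lemma~\ref{torus} applies. Thus $B\subset A_{2,P'Q'}$ for some pair $P',Q'$, and equality holds by comparing coranks.

Two distinct groups $A_{PQ}$ intersect in $J[p']$. So $\varphi$ induces an isomorphism $\varphi_0$ of the groups $A_0$, and it permutes the pairs of cusps. Three pairs form a triangle exactly when the corresponding subgroups of $A_0$ generate a group of corank $2$. A bijection between the edges of two complete graphs that preserves triangles is induced by a bijection of vertices. We use this to identify $E_1$ with $E_2$. Then $\varphi_0$ acts on each $a(A_{PQ})$ by a unit of $\prod_{\ell\ne p}\Z_\ell$. The relation $(P-Q)+(Q-R)=P-R$ shows that these units are all equal, say to $u$. By Lemma~\ref{count}, $u\mathcal S=\mathcal S$.

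Let $q=p^n$ with $n\ge r$. For $0<m<q-1$, let $\nu(m)$ be the number of elements of $\mathcal S\cap A_0[q-1]$ with numerator $m$ at $P$. Then $\nu(u\bmod(q-1))=\nu(1)=\nu(p^j)$ for $0\le j<n$.

Suppose that $m$ is not a power of $p$, and let $j$ be the position of a nonzero digit of $m$. Moving $m-p^j$ from $P$ to $Q$ embeds the set counted by $\nu(m)$ in the set counted by $\nu(p^j)$. The image omits the elements whose numerator at $Q$ is a power of $p$, and such elements exist because $n\ge r\ge3$. So $\nu(m)<\nu(1)$.

Therefore $u$ is a power of $p$ modulo every such $q-1$. By \eqref{HW}, multiplication by $u$ preserves $\gamma$, and we replace $\varphi$ by $u^{-1}\varphi$.
\end{proof}

\section{A group-theoretical reconstruction of Kummer characters}\label{s3}

Proposition~\ref{cusps} leaves open the possibility that $\varphi$ sends the character of a root of a unit to such a character plus an unramified one. We now rule this out.

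We use a theorem of J.~Boxall \cite{Box92,Box95}: if $\ell\ne p$ is a prime and $Y$ is a closed subset of an abelian variety over $\overline{\F}_p$, then the $\ell$-power torsion points of $Y$ lie in finitely many translates of abelian subvarieties, each contained in $Y$.

\begin{lemma}\label{box}
Let $Y\subset J$ be closed and let $\ell\ne p$.
\begin{enumerate}[(1)]
\item If $Y$ contains infinitely many points of a subgroup $T\cong\Q_\ell/\Z_\ell$, then $T\subset Y$.
\item If $Y\ne J$, there is $y\in J[\ell^\infty]$ with $p^ny\notin Y$ for all $n\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) One of the translates meets $T$ in a coset of an infinite subgroup of $T$, hence in $T$. (2) Each translate lies in a proper algebraic subgroup, since $J(k)$ is torsion. Choose $y$ outside these subgroups.
\end{proof}

We shall also use the estimate
\begin{equation}\label{growth}
\ord_p\#J(\F_{q^n})\le2g\ord_p(n)+O(1),
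\end{equation}
which follows from the formula $\#J(\F_{q^n})=\prod(1-\alpha_j^n)$ in the Frobenius eigenvalues.

Given distinct cusps $P,Q$ and an abelian subvariety $B\subset J$, let $Y(B)$ be the set of $z\in J$ such that
\[
z+c+B\subset\Theta_{jP+(p-1-j)Q}
\]
for some $0\le j<p$ and some cuspidal class $c$ of degree $1$. It is closed, stable under $B$, and different from $J$ by Lemma~\ref{theta}(2).

\begin{lemma}\label{hit}
There is a finite set $E_0\subset\Xb$, depending only on $\Xb$, with the following property. Assume that
\begin{equation}\tag{$*$}\label{star}
J\text{ contains no ordinary elliptic curve,}\quad\text{or}\quad E\supset E_0.
\end{equation}
Let $P,Q\in E$ be distinct, and let $B'\ne0$ be an abelian subvariety. Then there is $x\in\Theta_0$ such that
\begin{enumerate}[(a)]
\item $p^nx\notin Y(B')$ for all $n\ge0$;
\item $x_p$ is the class of $S'-S$, for disjoint, possibly empty, sets $S,S'\subset E\setminus\{P,Q\}$.
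\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $g\ge1$. Fix a prime $\ell_0\ne p$. In each case we shall choose an abelian subvariety $B\ne0$ with $Y(B')\subset Y(B)$. Lemma~\ref{box}(2) gives $y\in J[\ell_0^\infty]$ with all $p^ny$ outside $Y(B)$. The set $\Theta_0\cap(y+B)$ is nonempty because $\Theta_0$ is ample, and all its points satisfy (a). It remains to arrange (b).

Suppose first that $J$ contains no ordinary elliptic curve. Take $B\subset B'$ simple. If $B$ is a supersingular elliptic curve, then $x_p=0$ for every $x\in y+B$. Otherwise $\Theta_0\cap(y+B)$ contains an irreducible curve, and the Jacobian of its normalization surjects onto $B$. By the theorem of Anderson and Indik \cite{AI85} (see also \cite{Poo05}), the $\overline{\F}_p$-points of a curve project onto the primary component of its Jacobian at any given prime. So again we find $x$ with $x_p=0$.

Now let $J$ be arbitrary. We claim that only finitely many abelian subvarieties occur as a maximal abelian subvariety $B_0$ of an effective divisor $Y$ algebraically equivalent to $p-1$ times the theta divisor.

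These divisors form a family of finite type. By noetherianity, so do the closed sets $Y^\circ=\bigcap_{j\ge0}[j]^{-1}Y$. Consider the irreducible components of $Y^\circ$ of largest dimension among those containing $B_0$. Multiplication by $\ell_0$ maps this finite set to itself. So one of them, say $V$, satisfies $[N]V=V$ for a power $N>1$ of $\ell_0$. The degree of $[N^j]\colon V\to V$ equals $N^{2j\dim V}$. It also equals the number of $N^j$-torsion points that stabilize $V$. Hence $V$ is an abelian subvariety, and $V=B_0$. Thus $B_0$ has bounded degree. An abelian variety has finitely many abelian subvarieties of bounded degree, and the claim follows.

Add $J$ to this finite list, and let $B$ be the identity component of the intersection of the members that contain $B'$. Then $B\ne0$ and $Y(B')\subset Y(B)$. Moreover, $B$ belongs to a finite set depending only on $\Xb$. Let $\F_q$ be a field of definition for $\Theta_0$ and all possible $B$. The set $\Theta_0\cap(y+B)$ has bounded degree, so it has a point $x$ of bounded degree over $\F_q(J[\ell_0^\infty])$. Then $x\in J(\F_{q^n})$ with $\ord_p(n)$ bounded. By \eqref{growth}, $x_p$ lies in a finite group depending only on $\Xb$.

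Write each element of this group in three ways as a difference of reduced divisors, with all six supports disjoint. Let $E_0$ contain all these supports. One of the three expressions for $x_p$ avoids $P$ and $Q$.
\end{proof}

Now let $\varphi$ be as in Proposition~\ref{cusps}. Let $M$ be the group of divisors of degree $0$ on $E$ whose classes in $J_1$ and $J_2$ both have order prime to $p$. It has $p$-power index in the group of all divisors of degree $0$ on $E$. Each $\lambda\in M\otimes\Z_{(p)}$ is the divisor of a Kummer generator on $X_i$, unique up to $k^\times$. Denote the corresponding character by $\kappa_i(\lambda)$.

\begin{proposition}\label{kummer}
If $X_1$ satisfies \eqref{star}, then $\varphi\kappa_1=\kappa_2$.
\end{proposition}

\begin{proof}
The homomorphism $\tau=\varphi\kappa_1-\kappa_2$ takes values in $J_2[p']$ and kills the divisors that are principal on both curves. Choose $h>0$ such that every $h(P-Q)$, for $P,Q\in E$, is such a divisor. It suffices to prove that $\tau$ kills $h(P-Q)\Z[1/\ell]$ for all $P\ne Q$ and $\ell\ne p$. For $t\in T=\Z[1/\ell]/\Z$, write $\kappa_i(t)$ and $\tau(t)$ for the values at $th(P-Q)$.

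Suppose that $\tau(T)\ne0$. Then $T'=\varphi^{-1}\tau(T)\subset J_1$ is isomorphic to $\Q_\ell/\Z_\ell$. Let $B'$ be its Zariski closure, and take $x,S,S'$ from Lemma~\ref{hit}. Let $D_x$ be a divisor in the class $x$. For $N$ sufficiently divisible, the $\Q$-divisor
\[
D_x+\frac{p^{N-1}-1}{p^N-1}(S-S')
\]
becomes principal when multiplied by $p^N-1$. It therefore defines a character $\chi_0\in A_1$, unramified at $P$ and $Q$. Expanding in base $p$, we find $L(\chi_0)=x+S$ and $D(a(\chi_0))=(p-1)S$. We also find that every $D(p^na(\chi_0))$ is $(p-1)S$ or $(p-1)S'$, and that $s(p^na(\chi_0))=\#S$.

For $t\in T$ with $ht\ne0$, and unramified $\psi$, put
\[
\chi_1(t,\psi)=\chi_0+\kappa_1(t)+\psi,\qquad
\chi_2(t,\psi)=\varphi\chi_0+\kappa_2(t)+\psi .
\]
Then $\varphi\chi_1(t,\psi)=\chi_2(t,\varphi\psi+\tau(t))$. The criterion \eqref{defect} applies to these characters with $s=\#S+1$. By Lemma~\ref{theta}(1), it says that $\chi_i(t,\psi)$ is defective if and only if $p^n\psi\in Y_i(t,n)$ for some $n$. Here the closed sets $Y_i(t,n)\subset J_i$ range over a finite family, and each $Y_1(t,n)$ has the form
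\[
\Theta_{jP+(p-1-j)Q}-c-p^nx,\qquad c\text{ cuspidal of degree }1.
\]

Take $t=-\ell^{-m}$ with $m$ large. Then $L(\kappa_1(t))=Q$ and $D(a(\kappa_1(t)))=(p-1)Q$. Since $x+S+Q\in\Theta_{(p-1)(S+Q)}$, the character $\chi_1(t,0)$ is defective. Hence so is $\chi_2(t,\tau(t))$. The orders of these $\tau(t)$ are unbounded. Thus one set $Y_2(t_0,n_0)$ contains infinitely many points of $\tau(T)$, and so contains $\tau(T)$ by Lemma~\ref{box}(1).

It follows that $\chi_1(t_0,\psi)$ is defective for every $\psi\in T'$. By Lemma~\ref{box}(1) again, some $Y_1(t_0,n)$ contains $T'$, and hence $B'$. This says that $p^nx\in Y(B')$, contrary to the choice of $x$.
\end{proof}

\section{Cartier operators and units}\label{s4}

We next translate $\gamma$ into linear algebra and study the resulting operators.

For an unramified character $\chi$, let $e\colon\Omega_\chi\to\Omega_\chi^{\sst}$ be the $k$-linear projection along the nilpotent part. Since $k=\overline{\F}_p$, each form $\eta$ satisfies $e\eta=C^N\eta$ for all sufficiently divisible $N$. Put $V_\chi(Z)=\Omega_\chi(Z)^{\sst}$.

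Fix a place of $K^{\mathrm{sep}}$ above each cusp, so that residues are defined. Then $\Res_P\circ e=\Res_P$. For $\emptyset\ne Z'\subset Z$, residues identify $V_\chi(Z)/V_\chi(Z')$ with $k^{Z\setminus Z'}$.

\begin{definition}
A \emph{$Z$-unit} is an element of $K^\times$ with divisor supported on $Z$. A \emph{fractional $Z$-unit} is a Kummer generator $v$ whose divisor is integral and supported on $Z$. Its character $[v]$ is unramified. Put
\[
T_v\colon V_\chi(E)\to V_{\chi+[v]}(E),\qquad\eta\mapsto e(v\eta).
\]
A \emph{word} supported on $Z$ is a product $T_{v_m}\cdots T_{v_1}$, where the $v_j$ are fractional $Z$-units with $\sum[v_j]=0$. Up to a scalar, it is determined by the divisors of the $v_j$.
\end{definition}

If $v$ is regular at $P$, then $T_v$ multiplies $\Res_P$ by $v(P)$. Every word has an idempotent power, since its matrix has entries in a finite field.

\begin{lemma}\label{transfer}
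Let $\varphi$ be as in Propositions~\ref{cusps} and~\ref{kummer}, and let $\chi\in J_1[p']$. Let $\lambda_1,\dots,\lambda_m\in M$ satisfy $\sum\kappa_1(\lambda_j)=0$. Then the words with these divisors on $V_\chi(E)$ and on $V_{\varphi\chi}(E)$ have the same stable rank.
\end{lemma}

\begin{proof}
Work on either curve, with $N$ sufficiently divisible. Put $u=\prod v_j^{p^{N(j-1)}}\in K^\times$, so that
\[
C^{mN}\circ u=(C^N\circ v_m)\cdots(C^N\circ v_1).
\]
If $z^{p^{mN}-1}=u$, then $C^{mN}(z^{-1}\eta)=z^{-1}C^{mN}(u\eta)$. So the operator $C^{mN}\circ u$ on $\Omega_\chi(E)$ is conjugate to $C^{mN}$ on $\Omega_{\chi'}(E)$, where
\[
\chi'=\chi-\kappa\bigl(\dv(u)/(p^{mN}-1)\bigr).
\]
We have $|\ord_Pu|<p^{mN}-1$, so the operator lowers the order of every multiple pole. It sends forms with simple poles into $V_\chi(E)$. In fixed bases of the spaces $V$, the semilinear map $C^N\circ v_j$ has the same matrix as $T_{v_j}$, and its entries lie in $\F_{p^N}$.

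The stable rank of the word is therefore $\dim\Omega_{\chi'}(E)^{\sst}$. By \eqref{HWlog} and the properties of $\varphi$, this number is the same for both curves.
\end{proof}

\begin{lemma}\label{units}
Let $\emptyset\ne Z\subset E$ and $\mathcal O=\mathcal O(\Xb\setminus Z)$.
\begin{enumerate}[(1)]
\item Assume $\#Z\ge2g+3$. A subgroup of finite index in the group of $Z$-units generates a field $K^{p^j}$, and the $p^j$-th roots of its elements span a ring that contains a nonzero ideal of $\mathcal O$. For the full group one has $j=0$, and for that group the conclusion also holds if $g=0$ and $\#Z=2$.
\item Every nonzero $\mathcal O$-submodule $N\subset\Omega_\chi(Z)$ satisfies $e(N)=V_\chi(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K'$ be the field generated. Given $P\in Z$ and any other point $P'$, some element of the subgroup vanishes at $P$ and is invertible at $P'$. So $P$ is the only point in its fibre over $K'$. If $d$ is the separable degree of $K/K'$, the Hurwitz formula gives $(\#Z-2)(d-1)\le2g$. Hence $d=1$ and $K'=K^{p^j}$.

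The ring in question has normalization $\mathcal O$, so it contains the conductor. The full group has $j=0$ because its lattice of divisors is not $p$-divisible. The last case is that of $\mathbb G_m$, where it is clear.

(2) For large $n$ with $p^n\chi=\chi$, the map $C^n\colon N\to\Omega_\chi(Z)$ is surjective. This can be checked locally on the affine curve $\Xb\setminus Z$, where $C^n(t^{p^n-1}dt)=dt$. So every form is congruent to an element of $N$ modulo $\ker C^n$.
\end{proof}

The next lemma shows that one matrix coefficient of the $T_v$ determines the curve and the character.

\begin{lemma}\label{recog}
Let $\Xb_1,\Xb_2$ have genus $g$, and let each contain a copy of a set $Z$ with $\#Z\ge2g+3$. Let $\Lambda$ have finite index in the group of divisors of degree $0$ on $Z$. Let $\lambda\mapsto v_{i,\lambda}$ be homomorphisms $\Lambda\to K_i^\times$ with $\dv(v_{i,\lambda})=\lambda$. Let $\chi_i$ be unramified, let $0\ne\eta_i\in V_{\chi_i}(Z)$, and let $\mu_i$ be a nonzero linear form on $V_{\chi_i}(Z)$. Suppose that $\sigma\in\Aut(k)$ satisfies
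\[
\mu_2(T_{v_{2,\lambda}}\eta_2)=\sigma\bigl(\mu_1(T_{v_{1,\lambda}}\eta_1)\bigr)\qquad(\lambda\in\Lambda).
\]
Then $\sigma$ extends to an isomorphism $K_1\to K_2$ that takes $v_{1,\lambda}$ to $v_{2,\lambda}$, induces the identity on $Z$, and takes $\chi_1$ to $\chi_2$.
\end{lemma}

\begin{proof}
Extend $\mu_i$ to $\Omega_{\chi_i}(Z)$ by composing with $e$. Suppose first that the $v_{i,\lambda}$ generate $K_i$ over $k$, and let $R_i$ be their linear span. By Lemma~\ref{units}, the form $x\mapsto\mu_i(x\eta_i)$ vanishes on no nonzero ideal of $R_i$. So the kernel of $k[\Lambda]\to R_i$ is the largest ideal on which the induced form vanishes. Thus $\sigma$ matches the two kernels, and we obtain $K_1\cong K_2$.

Identify the two curves by this isomorphism, and put $z=\eta_2/\eta_1$. By Lemma~\ref{units}(1), there is a nonzero $f\in\mathcal O$ such that $zf$ is regular outside $Z$ and $\mu_2(z\xi)=\mu_1(\xi)$ for $\xi\in f\Omega_{\chi_1}(Z)$. Choose $n$ with $p^n\chi_i=\chi_i$ and $\mu_i(C^n\xi)^{p^n}=\mu_i(\xi)$ for all $\xi$. For $\xi\in f^{p^n}\Omega_{\chi_1}(Z)$ we get
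\[
\mu_2(z^{p^n}\xi)=\mu_2(zC^n\xi)^{p^n}=\mu_1(C^n\xi)^{p^n}=\mu_1(\xi)=\mu_2(z\xi).
\]
By Lemma~\ref{units}(2), $z^{p^n}=z$. So $z\in k$ and $\chi_1=\chi_2$.

In general the $v_{i,\lambda}$ generate $K_i^{p^{j_i}}$. We have $C^jT_{w^{p^j}}=T_wC^j$, and $C$ is bijective on the spaces $V$. So the displayed hypothesis passes to the $p^{j_i}$-th roots of the $v_{i,\lambda}$, the characters $p^{-j_i}\chi_i$, and the automorphism $\mathrm{Fr}^{j_1-j_2}\sigma$. The argument above applies to these data. Comparing divisors for $\lambda$ a multiple of $P-Q$, we find that $j_1=j_2$ and that the isomorphism is the identity on $Z$.
\end{proof}

Call $\chi\in J[p']$ \emph{rigid} if every automorphism of the scheme $\Xb$ that fixes $\chi$ and at least $2g+3$ cusps fixes all cusps.

\begin{lemma}\label{rigid}
If $g\ge1$ and $r\ge2g+3$, there is $\chi\in J[p']$ such that $\chi+c$ is rigid for every cuspidal $c\in J[p']$.
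\end{lemma}

\begin{proof}
For $Z\subset E$ with $\#Z\ge2g+3$, let $\Gamma_Z$ be the group of scheme automorphisms fixing $Z$ pointwise. A $k$-automorphism with $2g+3$ fixed points is trivial. So $\Gamma_Z$ embeds as an open subgroup of $\Aut(k)\cong\hat\Z$. In particular, $\Gamma_E=\Gal(k/\F_q)$ descends $\Xb$ to a finite field $\F_q$. Let $m$ be a common multiple of the indices $m_Z=[\Gamma_Z:\Gamma_E]$.

By \eqref{growth}, for each prime $\ell$ the group $J[p']$ has points whose degrees over $\F_q$ are arbitrarily large powers of $\ell$. Adding such points, we obtain $\chi$ of degree divisible by $m$. If $\sigma\in\Gamma_Z$ fixes $\chi+c$, then $\sigma^{m_Z}\in\Gamma_E$ fixes $c$, hence $\chi$. So $\sigma^{m_Z}\in\Gamma_E^m=\Gamma_Z^{mm_Z}$, and therefore $\sigma\in\Gamma_Z^m\subset\Gamma_E$.
\end{proof}

In positive genus the holomorphic forms interfere with the residues. The following proposition removes them.

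\begin{proposition}\label{kill}
Let $Z\subset E$. Assume that $\chi$ is rigid and $\#Z\ge\frac32g^2+2g+3$, or that $g=0$ and $\#Z\ge2$. Then some word in $Z$-units is nilpotent on $V_\chi(Z)$.
\end{proposition}

\begin{proof}
We drop $\chi$ from the notation. For $Z'\subset Z$, let $\rho(Z')$ be the least stable rank on $V(Z')$ of a word in $Z'$-units. If $v$ vanishes at all points of $Z'$ except one point $P$, then $T_vV(Z')\subset V(\{P\})$. Hence $\rho(Z')\le g$, which settles the case $g=0$. Similarly, $\rho(Z')=0$ for some $Z'\ne\emptyset$ implies $\rho(Z)=0$, by using a $Z$-unit that vanishes on $Z\setminus Z'$.

Starting from any $2g+3$ points and adding one point at a time, we are reduced to the following claim.
\begin{quote}
If $\#Z'\ge2g+3$, $\rho=\rho(Z')>0$, and $S=Z\setminus Z'$ has at least $\frac32\rho^2$ elements, then $\rho(Z'\cup\{P\})<\rho$ for some $P\in S$.
\end{quote}

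Let $\Gal(k/F)$ be the stabilizer of $\chi$ in $\Gamma_E$. The curve, the cusps and a Kummer generator of $\chi$ descend to the finite field $F$. So the spaces $V$ have $F$-structures, and each word in units is a scalar multiple of an $F$-rational operator.

Let $\varepsilon$ be an idempotent word in $Z'$-units of rank $\rho$ on $V(Z')$. Put $W=\varepsilon V(Z')$ and $\widetilde W=\varepsilon V(Z)$, so that $\widetilde W/W=k^S$. Let $G$ be the set of operators $\varepsilon w$ on $\widetilde W$, where $w$ is a word in $Z'$-units. They are diagonal and invertible on $k^S$, and invertible on $W$ by the minimality of $\rho$. Thus $G$ is a group, finite modulo scalars. By Lemma~\ref{units},
\begin{equation}\label{socle}
\text{every nonzero $G$-submodule of $\widetilde W$ contains $W$.}
\end{equation}
In particular, $W$ is irreducible.

\emph{Step 1: a unipotent element.} Let $G_0$ be the kernel of the action on $k^S$. It is finite, and it acts semisimply on $W$ by Clifford's theorem. We show that this action is not faithful.

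Suppose it is. If $G_0$ fixed a nonzero vector of $\widetilde W$, then \eqref{socle} would give $G_0=1$. Then $G$ would be diagonalizable, contradicting \eqref{socle}. So $\widetilde W^{G_0}=0$. By a theorem of Kov\'acs and Robinson \cite{KR91}, a finite completely reducible linear group of dimension $\rho$ has generators $g_1,\dots,g_d$ with $d\le\frac32\rho$. The map $\eta\mapsto(g_j\eta-\eta)_j$ embeds $\widetilde W$ in $W^d$. Hence $\rho+\#S\le\frac32\rho^2$, which is false.

So for some $P\in S$, an element of $G_0$ is trivial on $W$ but not on $W_P=\varepsilon V(Z'\cup\{P\})$. Write $W_P=W\oplus k\eta_P$ with $\eta_P$ rational over $F$. Let $G_P\subset\mathrm{GL}(W_P)$ be induced by the elements of $G$ that are trivial on $W_P/W$. It is $F$-rational. For $b\in W(F)$, let $g_b$ be the map that fixes $W$ and sends $\eta_P$ to $\eta_P+b$. The $b$ with $g_b\in G_P$ form a nonzero $G_P$-stable subgroup of $W(F)$.

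\emph{Step 2: every $g_b$ lies in $G_P$.} The image of $\F_p[G_P]$ in $\End_k(W)$ is a finite ring that spans $\End_k(W)$. By Wedderburn's theorems it equals $\mathrm M_\rho(F_1)$ in a suitable basis, for a subfield $F_1\subset F$. It contains $\varepsilon T_v$ for all $Z'$-units $v$ with $v(P)=1$.

Apply Lemma~\ref{recog} to a matrix coefficient in this basis, with $\Xb_1=\Xb_2=\Xb$. Every $\sigma\in\Gal(k/F_1)$ then extends to an automorphism of $\Xb$ that fixes $Z'$ and $\chi$. Since $\chi$ is rigid, $\sigma\in\Gal(k/F)$. So $F_1=F$, the ring is $\End_F(W(F))$, and $g_b\in G_P$ for all $b\in W(F)$.

\emph{Step 3: lowering the rank.} Choose $F$-rational $(Z'\cup\{P\})$-units $x$ and $y$ such that $\Res_P(xW)\ne0$ and $y(P)=0$. The first exists by Lemma~\ref{units}(1). They give maps
\[
\alpha=\varepsilon T_x\colon W\to W_P,\qquad\beta=\varepsilon T_y\colon W_P\to W .
\]
If $\beta$ or $\beta\alpha$ is singular on $W$, the claim holds. Otherwise, let $\mu\ne0$ be the $\eta_P$-coordinate of $\alpha$. On $W$ we have
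\[
\det(\beta g_b\alpha)=\det(\beta\alpha)\bigl(1+\mu((\beta\alpha)^{-1}\beta b)\bigr).
\]
The last term is a nonzero $F$-linear form in $b\in W(F)$, so it takes the value $-1$. For that $b$, the word $\beta g_b\alpha\varepsilon T_y$ has stable rank less than $\rho$ on $V(Z'\cup\{P\})$.
\end{proof}

Let $P,Q$ be distinct cusps, and put $Z=E\setminus\{P,Q\}$. Suppose that $\varepsilon$ is a word in $Z$-units that is idempotent on $V_\chi(E)$ with kernel $V_\chi(Z)$. A power of any word supplied by Proposition~\ref{kill} has this property. Let $\eta_P,\eta_Q$ be the basis of its image dual to $\Res_P,\Res_Q$.

Attach to a word $w$ the $2\times2$ matrix with entries
\[
w_{RR'}=\Res_R(w\eta_{R'})\qquad(R,R'\in\{P,Q\}).
\]
This is the matrix of $\varepsilon w\varepsilon$, and the matrix of $w\varepsilon w'$ is the product of those of $w$ and $w'$. If $w$ is supported on $E\setminus\{P\}$, then $w_{PQ}=0$ and $w_{PP}\ne0$. In this case $w$ defines the affine map
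\[
f_w(z)=(w_{QQ}z+w_{QP})/w_{PP}.
\]
The invertible $f_w$ have finite order, so they form a group.

\begin{proposition}\label{affine}
Assume that $g=0$, $r\ge4$ and $\chi=0$, or that $g\ge1$, $r\ge\frac32g^2+2g+5$ and $\chi$ is as in Lemma~\ref{rigid}. Then there are a word $\varepsilon$ as above, a word $w$ such that $f_w$ is a nontrivial translation, and a word $w^*$ with $w^*_{PQ}\ne0$. All divisors in these words can be taken divisible by any given power of $p$.
\end{proposition}

\begin{proof}
Proposition~\ref{kill} gives $\varepsilon$, and Lemma~\ref{units}(1) gives $w^*$. The last assertion follows from the others and the relation $C^dT_{v^{p^d}}=T_vC^d$, with $d$ sufficiently divisible.

Suppose that no $f_w$ is a nontrivial translation. Then the invertible $f_w$ commute, and they have a common fixed point $z_0$.

By Lemma~\ref{units}(1), the span $R$ of the $Z$-units contains a nonzero ideal $I$ of $\mathcal O(\Xb\setminus Z)$. We may assume that $I$ vanishes at $P$ and $Q$. Choose a nonconstant $Z$-unit $u$ with $u(P)=u(Q)=1$, and a point $\infty\in Z$. For large $j$ there is a fractional unit $v$ with
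\[
\dv(v)=p^j\ord_Q(u-1)\,(\infty-Q),\qquad v(P)=1,
\]
and the form $b(x)=\Res_Q(vx\eta_P)$ is nonzero on $I$. Put $m(x)=\Res_Q(vx\eta_Q)$, and let $c\ne0$ be the value of $v(u-1)^{p^j}$ at $Q$.

Proposition~\ref{kill} also applies to $\chi'=\chi+[v]$, giving $\varepsilon'$, $\eta'_P$ and $\eta'_Q$. Let $x$ be a $Z$-unit with $x(P)=1$, and let $n\in\Z$. Since $\eta_P$ is regular at $Q$, the operator $\varepsilon'T_{vxu^{np^j}}$ induces the affine map
\[
f_{x,n}(z)=\bigl(m(x)+nc\,x(Q)\bigr)z+b(x).
\]

We can return from $\chi'$ to $\chi$. Take a fractional unit of character $-[v]$ whose divisor is a large positive multiple of $\infty-Q$. Multiplying it by a suitable $Z$-unit, we obtain $v'$ with $\Res_Q(v'\eta'_Q)\ne0$. Then $\varepsilon T_{v'}$ induces an invertible affine map $f'$, and $f'f_{x,n}$ has the form $f_w$. So every invertible $f_{x,n}$ sends $z_0$ to $z_1=f'^{-1}(z_0)$.

We deduce that $b(x)=z_1-z_0c\,x(Q)$. Indeed, if $f_{x,n}$ is invertible for two values of $n$ modulo $p$, then $z_0=0$ and $b(x)=z_1$. Otherwise $p=2$, and the invertible one has slope $c\,x(Q)$. By linearity, $b(x)=z_1x(P)-z_0c\,x(Q)$ for all $x\in R$. Then $b$ vanishes on $I$, a contradiction.
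\end{proof}

\section{Weak bi-anabelian results over the algebraic closure of a finite field}\label{s5}

We can now compare the affine groups of two curves. The following statement contains Theorem~\ref{A}. It also gives Theorem~\ref{B}, once $E_0$ is enlarged to have at least $\frac32g^2+2g+5$ elements.

\begin{theorem}\label{main}
Let $k=\overline{\F}_p$. Assume that $g_1=0$ and $r_1\ge3$, or that $r_1\ge\frac32g_1^2+2g_1+5$ and $X_1$ satisfies \eqref{star}. Then $\Delta_1^{\meta}\cong\Delta_2^{\meta}$ if and only if $X_1\cong X_2$ as schemes.
\end{theorem}

\begin{proof}
Isomorphic schemes have isomorphic tame fundamental groups, so assume $\Delta_1^{\meta}\cong\Delta_2^{\meta}$. By Proposition~\ref{cusps} the curves have the same type $(g,r)$. This finishes the case $(0,3)$, which we now exclude. Take $\varphi$ as in Propositions~\ref{cusps} and~\ref{kummer}; note that \eqref{star} is automatic for $g=0$.

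Choose $\chi,P,Q,\varepsilon,w,w^*$ on $X_1$ as in Proposition~\ref{affine}, with all divisors in $M$. From here on all words have their divisors in $M$. Each is read both on $V_\chi(E)$ and on $V_{\varphi\chi}(E)$, and an upper index indicates the curve.

By Lemma~\ref{transfer}, $\varepsilon$ has stable rank $2$ on $X_2$. It is invertible on $V_{\varphi\chi}(E)/V_{\varphi\chi}(Z)=k^2$, hence nilpotent on $V_{\varphi\chi}(Z)$. After replacing $\varepsilon$ by a power, we have matrices and affine maps on both curves.

\emph{Step 1: the same entries vanish.} Take a word $T_v$ with $v$ invertible at $P$ and vanishing at $Q$. On both curves its matrix has a single nonzero entry, in position $(P,P)$. Call this word $\pi_P$, and define $\pi_Q$ symmetrically. For any word $x$,
\begin{align*}
\varepsilon\pi_Q\varepsilon x\varepsilon\text{ has stable rank }1&\iff x_{QQ}\ne0,\\
\varepsilon\pi_P\varepsilon w^*\varepsilon\pi_Q\varepsilon x\varepsilon\text{ has stable rank }1&\iff w^*_{PQ}\,x_{QP}\ne0.
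\end{align*}
Apply Lemma~\ref{transfer}. The case $x=w$ shows that $w^*_{PQ}\ne0$ on $X_2$ too. Hence, for $x$ supported on $E\setminus\{P\}$,
\[
f^1_x\text{ is invertible}\iff f^2_x\text{ is invertible},\qquad
f^1_x(0)=0\iff f^2_x(0)=0.
\]

\emph{Step 2: the slopes agree.} Let $H_i$ be the group of invertible maps $f^i_x$. The invertible pairs $(f^1_x,f^2_x)$ form a group with two actions on $k$, and the two stabilizers of $0$ coincide. The orbits of $0$ have at least two points, because of $w$. An affine map that fixes two points is the identity. So $f^1_x\mapsto f^2_x$ is an isomorphism $H_1\to H_2$.

This isomorphism matches the subgroups of translations, which consist of the elements of order dividing $p$. These subgroups are nonzero. Conjugation by $f^i_x$ acts on them as multiplication by the slope $m^i_x$ of $f^i_x$. Consequently a polynomial over $\F_p$ vanishes at a tuple of slopes $m^1_x$ if and only if it vanishes at the corresponding tuple $m^2_x$. So there is $\sigma\in\Aut(k)$ with $m^2_x=\sigma(m^1_x)$ for all $x$. By Step 1, this includes the words of slope $0$.

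\emph{Step 3: the curves agree.} Let $\Lambda$ be the group of divisors on $E\setminus\{P\}$ that are principal on both curves. Normalize the corresponding functions by $v_{i,\lambda}(P)=1$. The slope of $T_{v_{i,\lambda}}$ is $\Res_Q(T_{v_{i,\lambda}}\eta_Q)$. Lemma~\ref{recog} yields an isomorphism of schemes $\alpha\colon\Xb_1\to\Xb_2$. It is the identity on $E\setminus\{P\}$, matches the $v_{i,\lambda}$, and takes $\chi$ to $\varphi\chi$.

It remains to see that $\alpha(P)=P$. If $g=0$, take $\lambda$ to be a difference of two cusps; then $P$ is the only point where $v_{i,\lambda}=1$. If $g\ge1$, repeat the construction with the same $\chi$ and another cusp $P'$ in place of $P$. This gives $\alpha'$ with $\alpha'(P)=P$. The automorphism $\alpha'^{-1}\alpha$ fixes $\chi$ and $r-2\ge2g+3$ cusps. Since $\chi$ is rigid, it fixes $P$.
\end{proof}

\section{Specialization and a counterexample over larger fields}\label{s6}

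Finally, we show that the invariants $\gamma$ of the generic five-punctured line do not change under a general specialization to a one-parameter family. Let $p$ be odd, and put $\mathcal P=\F_p[\lambda_1,\lambda_2]$. For a matrix $B$, let $B^{(p)}$ be obtained by raising its entries to the $p$-th power. Given $h\in\F_p[t]$, a bar denotes the substitution $(\lambda_1,\lambda_2)=(t,h)$.

\begin{lemma}\label{wronski}
Let $\mathcal A$ be a finite set of $m\times m$ matrices over $\mathcal P$, with $m\le3$. There is a nonzero $\Psi\in\mathcal P[y_1,y_2]$ with the following property. If $\Psi(t,h,h',h'')\ne0$, then every nonzero entry of every product
\[
B_{n-1}^{(p^{n-1})}\cdots B_1^{(p)}B_0\qquad(B_j\in\mathcal A)
\]
remains nonzero after substitution.
\end{lemma}

\begin{proof}
Write $w\in\mathcal P^m$ as $\sum_{0\le i,j<p}\lambda_1^i\lambda_2^jw_{ij}^{(p)}$. Let $\rho(w)$ be the rank of the vectors $w_{ij}^{(p)}$ over $\F_p(\lambda_1,\lambda_2)$. Their span is the smallest subspace containing $w$ and stable under the partial derivatives $\partial_1,\partial_2$. We claim that the three vectors
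\begin{equation}\label{three}
w,\qquad\partial_1w+y_1\partial_2w,\qquad
\partial_1^2w+2y_1\partial_1\partial_2w+y_1^2\partial_2^2w+y_2\partial_2w
\end{equation}
have rank $\rho(w)$.

Let $N$ be the span of $w,\partial_1w,\partial_2w$. If $\dim N\le1$, then $N$ is stable and the claim is clear. If $\dim N=3$, the coefficient of $y_2$ in the determinant is nonzero. If $\dim N=2$, the first two vectors span $N$. Then either the rank is $3$, or the third vector lies in $N$. In the latter case all second derivatives lie in $N$, as $p$ is odd, and so $\rho(w)=2$.

Let $\delta$ bound the degrees of the entries in $\mathcal A$. For each nonzero $w$ of degree at most $2\delta$, choose a nonzero minor of \eqref{three} of size $\rho(w)$. Let $\Psi$ be the product of these minors and of all nonzero elements of $\mathcal P$ of degree at most $\delta$.

Let $c$ be a row of a product of length $n$, and let $v\in\mathcal P^m$ have degree at most $\delta$. We prove by induction on $n$ that $\bar c\bar v=0$ implies $cv=0$. For $n=0$ this follows from the choice of $\Psi$.

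For $n>0$, write $c=c_1^{(p)}B_0$ and $w=B_0v$. Then $w$ has degree at most $2\delta$, and the $w_{ij}$ have degree at most $\delta$. Differentiating the equation $\bar c_1^{(p)}\bar w=0$ in $t$, we see that $\bar c_1^{(p)}$ kills $\bar w,\bar w',\bar w''$. These vectors have rank $\rho(w)$ and lie in the span of the $\bar w_{ij}^{(p)}$, so they generate that span. Hence $\bar c_1\bar w_{ij}=0$ for all $i,j$. By induction $c_1w_{ij}=0$, and therefore $cv=0$.
\end{proof}

\begin{theorem}\label{counter}
Let $p$ be odd. Consider the curves
\[
X_\eta=\mathbb P^1\setminus\{0,1,\infty,\lambda_1,\lambda_2\}\ \text{over }\overline{\F_p(\lambda_1,\lambda_2)},\qquad
X_h=\mathbb P^1\setminus\{0,1,\infty,t,h\}\ \text{over }\overline{\F_p(t)}.
\]
Then $\Delta_{X_h}^{\meta}\cong\Delta_{X_\eta}^{\meta}$ for infinitely many $h\in\F_p[t]$. These $X_h$ represent infinitely many isomorphism classes of schemes.
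\end{theorem}

\begin{proof}
Let $c$ range over $0,1,\lambda_1,\lambda_2$. For digits $0\le d_c<p$ put $u_d=\prod(x-c)^{d_c}$. The operator $C\circ u_d$ preserves the space of forms $f(x)\,dx$ with $\deg f\le2$. On coefficient vectors it is $f\mapsto(B_df)^{(1/p)}$, for a $3\times3$ matrix $B_d$ over $\mathcal P$.

Apply Lemma~\ref{wronski} to each exterior power of the $B_d$. Let $\Psi$ be the product of the resulting polynomials and $\lambda_2(\lambda_2-1)(\lambda_2-\lambda_1)$. For $h=h_0^p+th_1^p+t^2h_2^p$, the triple $(h,h',h'')$ is an invertible linear transform of $(h_0^p,h_1^p,h_2^p)$. So $\Psi(t,h,h',h'')\ne0$ for infinitely many $h$. For such $h$, substitution preserves the rank of every composite of the operators $C\circ u_d$.

A nontrivial character $\chi$ has a Kummer generator $z^{-1}$ with $z^{p^n-1}=u=\prod(x-c)^{n_c}$, where $0\le n_c<p^n-1$. The operator $C^n\circ u$ is such a composite. The forms $z^{-1}f\,dx$ with $\deg f\le2$ have no poles away from $\infty$, and they include all forms in $\Omega_\chi(\{\infty\})$ with at most simple poles. By \eqref{HW}, the stable rank of $C^n\circ u$ is $\gamma(\chi)$ if $\chi$ is ramified at $\infty$, and $\gamma(\chi)+1$ otherwise. So $X_\eta$ and $X_h$ have the same function $\gamma$, and corresponding abelian covers have the same $p$-rank.

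The specialization map $\Delta_{X_\eta}\to\Delta_{X_h}$ is surjective, and is bijective on maximal prime-to-$p$ quotients \cite[Expos\'e XIII]{SGA1}. In genus zero it is therefore bijective on abelianizations. Let $H_\eta$ and $H_h$ be corresponding open subgroups containing the commutator subgroups. The two covers have the same type and $p$-rank. So $H_\eta^{\mathrm{ab}}\to H_h^{\mathrm{ab}}$ is a surjection between isomorphic finitely generated profinite groups, and is bijective. In the limit over $H_\eta$ we obtain $\Delta_{X_\eta}^{\meta}\cong\Delta_{X_h}^{\meta}$.

The scheme $X_h$ determines its image in the moduli scheme $M_{0,5}$ over $\F_p$, up to the action of $S_5$. That image is the generic point of the curve $\lambda_2=h(\lambda_1)$. Hence each isomorphism class of schemes contains only finitely many $X_h$.
\end{proof}

\end{document}
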